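\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand\R{\mathbb R}
\newcommand\dist{\mathsf d}
\newcommand\Ex{\mathsf E}
\newcommand\Sol{\mathsf{Sol}}
\newcommand\la{\lambda}
\newcommand\al{\alpha}
\newcommand\ep{\varepsilon}
\newcommand\Cc{\mathcal C}
\newcommand\Uc{\mathcal U}
\newcommand\Rc{\mathcal R}
\newcommand\ef{\mathfrak e}
\newcommand\gf{\mathfrak g}
\newcommand\sfr{\mathfrak s}
\newcommand\yb{\mathbf y}
\newcommand\rb{\mathbf r}
\newcommand\wh{\widehat}
\newcommand\sz[1]{\langle #1\rangle}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\sign{sign}
\numberwithin{equation}{section}
\newtheoremstyle{it}{9pt}{9pt}{\itshape}{0pt}{\bfseries}{}{ }{\thmnumber{(#2)}\thmname{ #1}}
\theoremstyle{it}
\newtheorem{thm}[equation]{Theorem.}
\newtheorem{pro}[equation]{Proposition.}
\newtheorem{lem}[equation]{Lemma.}
\newtheorem{cor}[equation]{Corollary.}

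\begin{document}
\title[The distance of Brownian motion on amenable Lie groups]
{The central limit theorem for the distance of Brownian motion and random walks on amenable Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any connected amenable Lie group, for example a solvable one, with any left invariant Riemannian metric. We prove that the distance of Brownian motion from its starting point, with or without drift, has a limit law at scale $\sqrt t$. The law is standard normal when the rate of escape is positive. Otherwise it is the law of the value of a random shortest path problem. In particular, the rescaled distance converges in law on every homogeneous Riemannian manifold with zero rate of escape. The proofs also cover random walks, including centred walks on cocompact lattices. This extends the theorem of Brofferio, Salvatori and Woess from $\Sol(\mathsf p,\mathsf q)$ to all connected amenable Lie groups.
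\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected amenable Lie group, that is, a connected Lie group which is compact modulo its solvable radical. Fix a left invariant Riemannian metric with distance $\dist$, and write $|g|=\dist(e,g)$. Let
$$Z_n=g_1\cdots g_n$$
be the random walk with independent steps of law $\mu$. We assume throughout that \emph{$|g_1|$ has moments of all orders, and the closed subgroup $G_\mu$ generated by $\supp\mu$ is cocompact.} Examples are Brownian motion with a left invariant drift, observed at integer times, and simple random walk on a cocompact lattice. By subadditivity, the \emph{rate of escape} $\ell=\lim|Z_n|/n$ exists almost surely. Our subject is the limit law of $(|Z_n|-\ell n)/\sqrt n$.

For Brownian motion with vertical drift on $\Sol(\mathsf p,\mathsf q)$, this law was found by {\sc Brofferio, Salvatori and Woess} \cite{BSW}. It is standard normal if $\ell>0$. If $\ell=0$, it is the law of
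\begin{equation}\label{eq:sol}
2\Bigl(\max_{[0,1]}w-\min_{[0,1]}w\Bigr)-|w(1)|\,,
\end{equation}
where $w$ is real Brownian motion. Earlier results of this kind are due to {\sc Grincevi\v cius} \cite{Gr} for the affine group and to {\sc Bertacchi} \cite{Be} for Diestel--Leader graphs. All three settings have a single height function and a nearly explicit distance.

Central limit theorems are well understood on semisimple groups, see {\sc Benoist and Quint} \cite{BQ}, and on nilpotent groups, see {\sc Cr\'epel and Raugi} \cite{CR} and {\sc B\'enard and Breuillard} \cite{BB}. For general solvable groups, the results known to us concern the order of magnitude of the distance. After work of {\sc Thompson} \cite{Th} on polycyclic groups, {\sc Brieussel, Tessera and Zheng} \cite{BTZ} recently proved Gaussian tail bounds at scale $\sqrt n$ for centred, compactly supported walks on connected amenable Lie groups. On the geometric side, precise distance estimates were obtained for Sol-type groups by {\sc Le Donne, Pallier and Xie} \cite{LPX}, and for their higher rank analogues by {\sc Levitin} \cite{Le}.

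We prove the following, with no further assumption on the group or the metric. If $\ell=0$, then
$$|Z_n|/\sqrt n\quad\text{converges in law}$$
(Theorem \ref{thm:zero}). If $\ell>0$ and $\mu$ is non-degenerate, for instance absolutely continuous, then
$$(|Z_n|-\ell n)/\sqrt n\quad\text{converges in law to a non-degenerate normal variable}$$
(Theorem \ref{thm:pos}). For Brownian motion, the first statement covers \emph{every} homogeneous Riemannian manifold with zero rate of escape. The two together cover all manifolds with a transitive solvable group of isometries, among them all homogeneous Hadamard manifolds (Corollary \ref{cor:BM}).

Here is an instance of the first limit. Let $G=\R^d\rtimes\R^r$, where the weights $\al$ of the action are real and non-zero, and let $w$ be Brownian motion in $\R^r$. Then the limit is the length of the shortest path from $0$ to $w(1)$ which meets each of the half-spaces $\{\al\ge\max_{[0,1]}\al(w)\}$. For $\Sol(\mathsf p,\mathsf q)$ this is \eqref{eq:sol}.

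The general case is harder because the exponentially distorted subgroup $E$ of $G$ need not be abelian. Whether a short path reaches a given point then depends on the real solvability of polynomial equations, and estimates for the sizes of the coordinates do not decide this. After the preliminaries of \S\ref{s:basic}, we show in \S\ref{s:metric} that the distance is asymptotically determined by a nilpotent coordinate together with the \emph{signs} of countably many polynomials. In \S\ref{s:signs} we prove that along a centred walk these signs converge jointly in law. They are governed by independent random variables attached to the local maxima of the height functions. The first theorem follows in \S\ref{s:zero}.

In \S\ref{s:pos} we treat $\ell>0$, and show that $|Z_n|$ differs by $o(\sqrt n)$ from the value of a homomorphism $G\to\R$. The point is that all the other coordinates of $Z_n$ can be produced by slightly bending a geodesic.

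\section{Basic facts}\label{s:basic}

A \emph{triangulable} group is a simply connected solvable Lie group for which all $\ad X$ have real eigenvalues. The letter $A$ denotes constants that depend only on the group, the metric and the choices made in this section. We start with a form of the classical semisimple splitting; compare with \cite{AG}.

\begin{lem}\label{lem:hull}
After passing to a finite cover and dividing by a compact normal subgroup, $G$ is a closed subgroup of $\wh G=S\rtimes K$, where $S$ is triangulable and $K$ is a compact connected Lie group. Moreover $GK=\wh G$, the image of $G$ in $K$ is dense, and $[\wh\gf,\wh\gf]=[\gf,\gf]$.
\end{lem}

\begin{proof}
The universal cover is $R\rtimes L$, with $R$ solvable and $L$ compact semisimple. Let $\mathfrak n$ be the nilradical of $\mathfrak r$, and $\mathfrak a$ a Cartan subalgebra of the centraliser of $L$ in $\mathfrak r$, so that $\mathfrak r=\mathfrak a+\mathfrak n$. For $X\in\mathfrak a$, let $D(X)$ be the elliptic part of $\ad X$. These derivations commute, depend linearly on $X$, vanish for $X\in\mathfrak n$, annihilate $\mathfrak a+\mathfrak l$ and take values in $[\gf,\gf]$. They define a homomorphism $\tau$, trivial on the nilradical, from $R$ onto a dense subgroup of a torus $\mathbb T$ of automorphisms. Put $K=\mathbb T\times L$ and $S=\{r\tau(r)^{-1}:r\in R\}$. Then $R\rtimes K=S\rtimes K$ has the required properties for the universal cover.

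A finite cover of $G$ is the quotient of $R\rtimes L$ by a discrete central subgroup $Z\subset R$. For $z\in Z$ all eigenvalues of $\Ad z$ are $1$, so $\tau(z)=e$ and $z\in S$. The vector $\log z\in\sfr$ is killed by $\ad\gf$, hence by the elliptic parts $D(X)$, so it is central in $\wh\gf$. Thus $Z$ is a lattice in a central vector subgroup of $S\rtimes K$, and we divide by the latter.
\end{proof}

These operations change distances by a bounded amount and preserve our hypotheses, so we assume $G\subset\wh G$. If $G$ is triangulable, we take $K=\{e\}$. Write $g=s(g)k(g)$ and call $k(g)$ the \emph{rotation} of $g$. The map $s:G\to S$ is a surjective quasi-isometry. Let $V=S/[S,S]$, and let $\pi(g)$ be the image of $s(g)$ in $V$. Then
\begin{equation}\label{eq:cocycle}
\pi(gg')=\pi(g)+k(g)\pi(g')\,,\qquad
\pi(g_0gg_0^{-1})=k(g_0)\bigl(\pi(g)+b-k(g)b\bigr),
\end{equation}
where $b=-\pi(g_0^{-1})$ can be any vector in $V$. The largest vector group quotient of $G$ is $p:G\to V^K$, where $p(g)$ is the $K$-average of $\pi(g)$. We extend the quotient Euclidean structure of $V^K$ to a $K$-invariant one on $V$.

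\subsection*{Roots}
The \emph{roots} are the non-zero weights of the adjoint representation of $\sfr$. They are linear forms on $V$, and they are $K$-invariant because $K$ is connected. So $\sfr$ has a $K$-fixed element on which no root vanishes. Its generalised null space is a $K$-invariant Cartan subalgebra $\mathfrak c$. The generalised root spaces of $\mathfrak c$ generate a nilpotent ideal
$$\ef=\ef_0\oplus\bigoplus_{\al\ \mathrm{root}}\ef_\al\,,\qquad \ef_0=\ef\cap\mathfrak c\,.$$
The group $E=\exp\ef\subset G$ is the \emph{exponential radical}, and $S/E$ is nilpotent. The \emph{size} of $x\in E$ is $\sz x=\log(2+\|\log x\|)$. By {\sc Guivarc'h} \cite{Gu} and {\sc Osin} \cite{Os},
$$|x|\le A\sz x\quad\text{and}\quad \sz x\le A(1+|x|)\,.$$
For a \emph{ray} $\rho=\R_{>0}\al$ through a root, put $E_\rho=\exp\bigoplus_{\beta\in\rho}\ef_\beta$.

Each $x\in E$ is a product of a fixed number of \emph{letters}. These are elements of $\exp\ef_\al$, for a fixed sequence of roots $\al$, and they depend polynomially on $x$. To obtain them, descend the lower central series and realise brackets of root vectors by group commutators.

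\subsection*{Nilpotent coordinates}
Let $H$ be the free nilpotent Lie group of step $\dim S$ on $V$. It has dilations $\delta_\la$ and a $K$-invariant Carnot--Carath\'eodory distance $\dist_H$. A $K$-equivariant linear section $V\to\mathfrak c$ extends to an equivariant homomorphism $\iota:H\to S$, and $S=E\,\iota(H)$.

In \S\ref{s:pos} a vector $v\in V^K$ will be given. Following \cite{BB}, we then add a generator $\chi$ of degree $2$. Thus $F\supset H$ is the free nilpotent group of the same step on $V\oplus\R\chi$, with $\delta_\la\chi=\la^2\chi$. The group $K$ fixes $\chi$, and $\iota(\chi)=\iota(v)$. When no such vector is in use, $F=H$. Put
$$\Cc=\{c=(y,k)\in F\rtimes K:\ \iota(y)k\in G\}\,,$$
and write $y(c)=y$. Every $y\in F$ occurs. We use the same symbol for $c$ and its image in $G$. If $y(c)\in H$, then $|c|\le A(1+\dist_H(e,y(c)))$. Lifting paths from $S/E$ to $H$, we write each $g\in G$ measurably as
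\begin{equation}\label{eq:lift}
g=xc\,,\qquad x\in E,\quad y(c)\in H,\quad \sz x+\dist_H(e,y(c))\le A(1+|g|)\,.
\end{equation}

A \emph{chain} is a product $g=x_1c_1\cdots x_mc_m$ with $x_i\in E$ and $c_i\in\Cc$. We put $c_{(i)}=c_1\cdots c_i=(y_{(i)},k_{(i)})$ and $W_i=\pi(c_{(i)})$. Let $r\ge1$ be a bound for all $\sz{x_i}$ and all $\log(2+\|\log y(c_i)\|)$. Then
\begin{equation}\label{eq:chain}
g=u\,c_{(m)}\,,\qquad u=\prod_{i=1}^m c_{(i-1)}\,x_i\,c_{(i-1)}^{-1}\in E\,.
\end{equation}

\subsection*{Expansion of polynomials}
Let $\Uc$ be the enveloping algebra of $\ef$ modulo a large power of its augmentation ideal. It is finite dimensional, graded by weights, and spanned by $E$. Any given polynomial $f$ on $E$ is the restriction of a linear form on such an algebra. For $\beta$ on a ray $\rho$, let $\Uc_\beta$ be the part of weight $\beta$ of the span of $E_\rho$. We write $z_\beta\in\Uc_\beta$ for the corresponding component of $z\in E_\rho$. An element $c=(y,k)$ acts on $\Uc_\beta$ as
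$$e^{\beta(\pi(c))}\,\mathsf n(y)\,k\,,$$
where $\mathsf n(y)$ is unipotent and polynomial in $y$.

A \emph{pattern} of $f$ is a sequence $(\beta_1,\dots,\beta_N)$, $N\ge0$, with $f(\Uc_{\beta_1}\cdots\Uc_{\beta_N})\ne0$. There are finitely many, and at least one if $f\neq0$. Split each $x_i$ in \eqref{eq:chain} into letters $z=1+\sum z_\beta$ and multiply out. This writes $f(u)$ as a sum of polynomially many (in $m$) \emph{terms}. A term is given by a pattern and by $N$ letters, taken in order from steps $i_1\le\dots\le i_N$. Its absolute value is at most
\begin{equation}\label{eq:term}
\exp\Bigl(\sum_j\beta_j(W_{i_j-1})+A_f(r+\log m)\Bigr).
\end{equation}

\subsection*{The invariance principle}
Let $K_\mu$ be the closure of $k(G_\mu)$, and let the \emph{drift} $v$ be the $K_\mu$-average of $\Ex\,\pi(g_1)$. The operator $I-\Ex\,k(g_1)$ is invertible on the orthogonal complement of $V^{K_\mu}$. Conjugating the walk by a fixed element changes $|Z_n|$ by a bounded amount. By \eqref{eq:cocycle} we may therefore assume that $\Ex\,\pi(g_1)=v$. Then $\pi(Z_n)-nv$ is a martingale, and $\pi(Z_n)/n\to v$. In particular, $\ell=0$ implies $v=0$.

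We regard $Z_n=u_nc_{(n)}$ as a chain by applying \eqref{eq:lift} to each step. If $0\ne v\in V^K$, we add $\chi-v$ to each $\log y(c_i)$, which does not change its image under $\iota$.

\begin{lem}\label{lem:donsker}
Suppose either that $v=0$, or that $K_\mu=K$ and $p(g_1)$ has non-singular covariance. Then $\yb^n(t)=\delta_{1/\sqrt n}\,y_{(\lfloor nt\rfloor)}$ converges in law, uniformly on $[0,1]$, to the left invariant diffusion $\yb$ on $F$ with generator
$$\tfrac12\sum_{j\ge1} Y_j^2+Y_0\quad(v=0),\qquad \tfrac12\sum_{j\ge1} Y_j^2+Y_0+\chi\quad(v\ne0).$$
Here $(Y_j)_{j\ge1}$ is a basis of $V$, and $Y_0\in[V,V]$.
\end{lem}

\begin{proof}
This is the standard argument of \cite{SV2}. The $V$-part of $y(c_1)$ is centred. For $\varphi\in C_c^\infty(F)$, Taylor's formula therefore gives, uniformly in $z$ and $k$,
$$\Ex\,\varphi\bigl(z\,\delta_{1/\sqrt n}(k\,y(c_1))\bigr)-\varphi(z)=n^{-1}\mathfrak L_k\varphi(z)+o(1/n)\,,$$
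where $\mathfrak L_k$ is a left invariant second order operator depending continuously on $k$. This yields tightness, with continuous limits. Over long stretches of time, $k_{(i)}$ equidistributes in $K_\mu$. So every limit solves the martingale problem for $\int_{K_\mu}\mathfrak L_k\,dk$, which has the stated form.

It remains to show that the span $V'$ of the $Y_j$, $j\ge 1$, is $V$. It is $K_\mu$-invariant and contains $\pi(g_1)-v$ almost surely. Hence $\pi(G_\mu)\subset V'+\R v$, and $V'+\R v=V$ by cocompactness. Under the second hypothesis $V'$ contains its projection to $V^K$, which is all of $V^K$. So in both cases $v\in V'$.
\end{proof}

The $V$-part $w$ of $\yb$ is a non-degenerate Brownian motion. By H\"ormander's theorem, $\yb(t)$ has a smooth density for $t>0$. This density is on $H$ if $v=0$, and on the hypersurface where the $\chi$-coordinate equals $t$ if $v\ne0$.

\section{Estimates for the metric}\label{s:metric}

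We first show that a chain whose projection is nearly straight is close to $\Cc$. The splitting in the proof is familiar from boundary theory; compare with {\sc Kaimanovich} \cite{Ka}. For $b\in V$, let $E_b\subset E$ be the subgroup generated by the root spaces $\ef_\al$ with $\al\ne0$ and $\al(b)=0$.

\begin{lem}\label{lem:straight}
There is a finite set $\Omega$ of $K$-invariant linear forms on $V$, containing $0$, with the following property. Given a chain and $b\in V$, let $M_-\ge0$ and $M_0\ge0$ be upper bounds for $\gamma(W_j-W_i)$ over all $i\le j$ and all $\gamma\in\Omega$ with $\gamma(b)<0$, respectively $\gamma(b)=0$. Then $g=x\,u'\,c_{(m)}\,x'$, where $x,x'\in E$, $u'\in E_b$ and
$$\sz x+\sz{x'}\le A(M_-+r+\log m)\,,\qquad \sz{u'}\le A(M_-+M_0+r+\log m)\,.$$
\end{lem}

\begin{proof}
Split $\ef=\ef^-\oplus\ef^0\oplus\ef^+$ according to the sign of $\al(b)$. Then $u=u^-u^0u^+$, with factors depending polynomially on $u$. The group $E_b$ is normal in $E^0$. Only finitely many splittings occur, so one algebra $\Uc$ serves for all the coordinates below. Let $\Omega$ consist of its weights and their negatives.

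Suppose that $f$ is right invariant under a subgroup with graded Lie algebra $\mathfrak m$. Then $f(\Uc\mathfrak m)=0$. By the Poincar\'e--Birkhoff--Witt theorem, each tail $\gamma_j=\beta_j+\dots+\beta_N$ of a pattern of $f$ is a (possibly empty) sum of weights of $\ef/\mathfrak m$. Moreover, for $0=t_0\le t_1\le\dots\le t_N$,
$$\sum_j\beta_j(W_{t_j})=\sum_j\gamma_j(W_{t_j}-W_{t_{j-1}})\,.$$
The coordinates of $u^-$, and those of $u^0$ modulo $E_b$, are right invariant under $E_bE^+$. For them $\gamma_j(b)<0$ or $\gamma_j=0$, so \eqref{eq:term} gives the first bound. The coordinates of $u^0$ are right invariant under $E^+$. For them $\gamma_j(b)\le0$, which gives the second bound. Thus $u^-u^0=xu'$ as required.

A coordinate of $u^+$ of weight $\al$ is left invariant under $E^-E^0$. Its patterns have sum $\al$, and their initial sums are zero or positive on $b$. Summation by parts from the other end gives $\sum\beta_j(W_{t_j})\le\al(W_m)+AM_-$. This is the first bound for $x'=c_{(m)}^{-1}u^+c_{(m)}$.
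\end{proof}

In the rest of this section $F=H$. For $w\in V$ define
$$q(w)=\liminf\,\dist(g,g')/\la\qquad\text{as }\la\to\infty\text{ and }(\pi(g')-\pi(g))/\la\to w\,.$$
Then $\|w\|/A\le q(w)\le A\|w\|$, and $q$ is the Euclidean norm if $K$ is trivial. The next proof follows the ideas of {\sc Pansu} \cite{Pa} and {\sc Breuillard} \cite{Br}.

\begin{lem}\label{lem:q}
If $c,c'\in\Cc$ depend on $\la\to\infty$ and $\delta_{1/\la}(y(c)^{-1}y(c'))\to\exp w$, then $\dist(c,c')/\la\to q(w)$. The function $q$ is a $K$-invariant norm.
\end{lem}

\begin{proof}
The lower bound holds by definition. Given $\ep>0$, choose a finite set $B\subset G$ whose rotations are $\ep$-dense in $K$. Then choose $g,g'$ and $\la_0\ge\ep^{-1}\max_{a\in B}|a|$ with
$$\|\pi(g')-\pi(g)-\la_0w\|\le\ep\la_0\,,\qquad\dist(g,g')\le(q(w)+\ep)\la_0\,.$$
Starting from $c$, make $\lfloor\la/\la_0\rfloor$ steps of the form $a\,g^{-1}g'$, where $a\in B$ brings the current rotation within $\ep$ of $k(g)$. Each step changes $\pi$ by $\la_0(w+O(\ep))$. Lift the steps by \eqref{eq:lift}, and let $c''$ be the product of their $\Cc$-parts. Lemma \ref{lem:straight}, with $b=w$, gives $|c''|\le\la(q(w)+O(\ep))+o(\la)$.

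Every limit point of $\delta_{1/\la}(y(c)^{-1}y(cc''))$ is the endpoint of a horizontal path with velocity $w+O(\ep)$. So $\limsup\dist(cc'',c')/\la$ tends to $0$ with $\ep$, and the upper bound follows. Concatenation now shows that $q$ is subadditive. It is clearly symmetric, homogeneous and invariant under the dense subgroup $k(G)$ of $K$.
\end{proof}

Let $H_E=\iota^{-1}(E)$. As $\la\to\infty$, the Lie algebras of the groups $\delta_{1/\la}H_E$ converge to that of a subgroup $H_\infty$. For $T>1$ and rational numbers $r=(r_\al)$ indexed by the weights of $\ef$, including $0$, define the box
$$B_T(r)=\Bigl\{\exp\sum X_\al:\ X_\al\in\ef_\al\,,\ \|X_\al\|\le T^{r_\al}\Bigr\}.$$
An \emph{itinerary} is a finite sequence $\rb=(r^0,\dots,r^N)$, and $B_T(\rb)=B_T(r^0)\cdots B_T(r^N)$. By the Tarski--Seidenberg theorem, the condition $u\in B_T(\rb)$ is decided by the signs of finitely many polynomials in $(u,T)$. Let $\mathcal P$ be the countable family of polynomials obtained from all itineraries. For $y\in H$ and a set $\Rc$ of itineraries, put
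\begin{equation}\label{eq:Phi}
\Phi(y,\Rc)=\inf\Bigl\{\sum_{i=1}^Nq(w_i)+A_0\sum_{i=0}^N\max_\al\bigl(r^i_\al-\al(z_i)\bigr)^++A_0\,\dist_H(z_N,yH_\infty)\Bigr\}.
\end{equation}
The infimum is over $\rb\in\Rc$ and $w_1,\dots,w_N\in V$. Here $z_i=\exp w_1\cdots\exp w_i$, weights are evaluated on $V$-parts, and $A_0$ is any sufficiently large constant.

\begin{pro}\label{pro:metric}
Let $\la=\la_n\to\infty$ and $h_n=u_nc_n$, where $u_n\in E$, $c_n\in\Cc$ and $\delta_{1/\la}y(c_n)\to y$. Suppose that $\sign f(u_n,e^\la)$ is eventually constant for each $f\in\mathcal P$. These signs determine the set $\Rc$ of itineraries for which $u_n\in B_{e^\la}(\rb)$ eventually, and
$$\lim_{n\to\infty}|h_n|/\la=\Phi(y,\Rc)\in[0,\infty]\,.$$
\end{pro}

\begin{proof}
\emph{Upper bound.} Take $\rb\in\Rc$ and $w_1,\dots,w_N$, and write $u_n=b_0\cdots b_N$ with $b_i\in B_{e^\la}(r^i)$. Choose $a_i\in\Cc$ with $y(a_i)=\delta_\la z_i$ and $a_0=e$. With $x_i=a_i^{-1}b_ia_i$,
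\begin{equation}\label{eq:route}
h_n=x_0\,(a_0^{-1}a_1)\,x_1\cdots(a_{N-1}^{-1}a_N)\,x_N\,(a_N^{-1}c_n)\,.
\end{equation}
We have $\sz{x_i}\le\la\max_\al(r^i_\al-\al(z_i))^++o(\la)$, and Lemma \ref{lem:q} applies to $a_{i-1}^{-1}a_i$. Elements of $H_E$ whose coordinates are polynomially bounded in $\la$ have length $O(\log\la)$ in $G$. Hence $|a_N^{-1}c_n|\le A\la\,\dist_H(z_N,yH_\infty)+o(\la)$. Adding these estimates gives $\limsup|h_n|/\la\le\Phi$.

\emph{Lower bound.} We use coarse differentiation, in the spirit of \cite{EFW}. Pass to a subsequence along which $|h_n|/\la\to L<\infty$. Cut a minimising geodesic from $e$ to $h_n$ into $\lceil\la\rceil$ equal steps, and lift them by \eqref{eq:lift} to a chain. Along a further subsequence, its path in $H$, rescaled by $\delta_{1/\la}$, converges to a Lipschitz, hence horizontal, path $\zeta:[0,1]\to H$. Its endpoint lies in $yH_\infty$. Let $\bar\zeta$ be the projection of $\zeta$ to $V$.

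Divide $[0,1]$ into $N$ equal intervals. On the $i$-th one, let $w_i$ be the increment of $\bar\zeta$, and $\ep_i$ the maximal deviation of $\bar\zeta$ from its linear interpolation. By the definition of $q$ we have $\sum q(w_i)\le L$. As $N\to\infty$, the derivatives of the interpolations converge to that of $\bar\zeta$ in $L^1$. Therefore $\sum\ep_i\to0$ and $z_N\to\zeta(1)$.

Apply Lemma \ref{lem:straight} to the $i$-th part of the chain, with $b=w_i$. We obtain an identity of the form \eqref{eq:route}, in which the $a_i$ are now partial $\Cc$-products of the chain and
$$\sz{x_i}\le A(\ep_i+\ep_{i+1})\la+o(\la)\qquad(\ep_0=\ep_{N+1}=0).$$
The last factor $a_N^{-1}c_n$ lies in $E$ and has size $O(\log\la)$, and we have compensated for it in $x_N$. Thus $u_n=\prod a_ix_ia_i^{-1}$ lies in $B_{e^\la}(\rb)$ for infinitely many $n$, whenever $r^i_\al>\al(z_i)+A(\ep_i+\ep_{i+1})$ for all $i$ and $\al$. Since the signs stabilise, $\rb\in\Rc$. Letting $N\to\infty$ gives $\Phi\le L$.
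\end{proof}

\section{Signs of polynomials along the random walk}\label{s:signs}

In this section $v=0$ and $\la=\sqrt n$. Recall that $Z_n=u_nc_{(n)}$. Our goal is the following.

\begin{thm}\label{thm:signs}
For every countable family of polynomials $f$ on $E\times\R$, the path $\yb^n$ and the variables $\sign f(u_n,e^{\sqrt n})$ converge jointly in law.
\end{thm}

We first locate the dominant terms in \eqref{eq:term}. For a polynomial $f\ne0$ on $E$, put
$$\Lambda_f=\max\Bigl\{\sum_j\beta_j(w(t_j)):\ (\beta_j)\text{ a pattern of }f,\ \ 0\le t_1\le\dots\le t_N\le1\Bigr\}.$$

\begin{lem}\label{lem:max}
Almost surely, there are times $0<\tau_1<\dots<\tau_l<1$, $l\ge 0$, and non-zero forms $\sigma_1,\dots,\sigma_l$ such that $\tau_i$ is a local maximum of $\sigma_i(w)$, and every maximiser for $\Lambda_f$ has the following form. Each $t_j$ is one of the $\tau_i$, and the $\beta_j$ placed at $\tau_i$ are positive multiples of $\sigma_i$ with sum $\sigma_i$.
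\end{lem}

\begin{proof}
Fix a form $\sigma\ne0$, and let $\tau$ be the time of the maximum of $\sigma(w)$ on a rational interval. Seen backwards from $\tau$, the depth of $\sigma(w)$ is a Brownian meander \cite{De}. Its law is locally absolutely continuous with respect to that of the three-dimensional Bessel process \cite{Im}. The complementary coordinates of $w$ form an independent Brownian motion. Scaling and Blumenthal's law show that almost surely, for every $z$ with $\sigma(z)\le0$,
\begin{equation}\label{eq:zoom}
(0,z)\ \text{ is a limit point of }\ \ep^{-1/2}\bigl(w(\tau-2\ep)-w(\tau),\,w(\tau-\ep)-w(\tau)\bigr)
\end{equation}
as $\ep\to0$. This holds simultaneously at all interior local maxima of $\sigma(w)$.

Consider the weights that a maximiser places at one time $\tau$, and let $\sigma$ be their sum. If $\sigma=0$, move the first one, $\beta$, to a time $s$ and the others to $s'>s$, both near $\tau$. This gains $\beta(w(s)-w(s'))$, which can be made positive. So $\sigma\ne0$. Moving all of them together shows that $\tau$ is a local maximum of $\sigma(w)$, and almost surely $0$ and $1$ are not. If one of these weights $\beta$ is not a positive multiple of $\sigma$, choose $z$ with $\sigma(z)\le0<\beta(z)$. Move $\beta$ to $\tau-\ep$ and its predecessors at $\tau$ to $\tau-2\ep$. By \eqref{eq:zoom}, this increases the value for suitable $\ep$, a contradiction.

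Finally, $\Lambda_f$ is a convex function of $w$. So it is almost surely differentiable in each direction $h$ of a countable dense subset of the Cameron--Martin space. Then $\sum\beta_j(h(t_j))$ is the same for all maximisers, and these numbers determine the $\tau_i$ and $\sigma_i$.
\end{proof}

Let $I\subset(0,1)$ be a closed rational interval, and $\rho$ a ray through a root $\al$. Let $i_*$ be the first index in $nI$ at which $\al(W_i)$ is maximal. Let $u_{I,\rho}\in E_\rho$ be what remains of the product \eqref{eq:chain} for $u_n$ when we keep only the letters on $\rho$ from the steps in $nI$. Define the \emph{mark}
$$\xi^n_{I,\rho}=y_{(i_*)}^{-1}\,u_{I,\rho}\,y_{(i_*)}\in E_\rho\,.$$
Let $\bar E_\rho$ be the quotient of $E$ by the normal subgroup generated by the root spaces off $\rho$. The map $E_\rho\to\bar E_\rho$ is onto.

\begin{pro}\label{pro:marks}
There are probability measures $\nu_\rho$ on $E_\rho$ with the following properties.

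\emph{(a)} For disjoint intervals $I_1,\dots,I_l$ and any rays $\rho_1,\dots,\rho_l$, the variables $\yb^n$ and $\xi^n_{I_1,\rho_1},\dots,\xi^n_{I_l,\rho_l}$ converge jointly in law to independent variables. The limit marks have laws $\nu_{\rho_j}$.

\emph{(b)} The image of $\nu_\rho$ in $\bar E_\rho$ gives no mass to any proper algebraic subset.
\end{pro}

\begin{proof}
\emph{Step 1. Ladder blocks.} We use the classical decomposition of a path at its maximum; compare with {\sc Tanaka} \cite{Ta}. The \emph{height} $\al(W_i)$ is a centred, non-degenerate real random walk. A \emph{left block} is a sequence of steps stopped when the height first becomes positive. A \emph{right block} is a sequence stopped at the first positive time when the height is $\le0$, read in reverse order. By recurrence, both have probability laws. Their lengths have tails $O(t^{-1/2})$.

Cut a finite sequence of steps at the first maximum of its height. The first part is uniquely a concatenation of left blocks, and the second one of right blocks. Under the measure $\mathbf M=\sum_m\mu^{\otimes m}$, the weight of a sequence is the product of the weights of its blocks.

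Let $J$ be the set of integers in $[\,n|I|,\,n|I|+n^{3/4}]$, and sample an \emph{old} sequence of steps with length uniform in $J$. At its maximum, insert $a_-$ independent left blocks followed by $a_+$ independent right blocks, where $a_\pm$ are independent and uniform in $[n^{1/4},2n^{1/4}]$. For given $a_\pm$ the insertion is injective, so the law of the \emph{new} sequence is at most $\mathbf M/|J|$. The inserted length is $O(\sqrt n)$ in probability, so the new length lies in $J$ with probability tending to $1$. Hence the total variation distance between the laws of the new and the old sequence tends to $0$. We may therefore study the new one.

\emph{Step 2. The mark.} Let a step $xc$ act on $E_\rho$ by $z\mapsto x^\rho\,czc^{-1}$, where $x^\rho$ is the product of the letters of $x$ on $\rho$. The mark equals $k_{(i_*)}(\xi_-^{-1}\xi_+)$. Here $\xi_+$ is the image of $e$ under the product of the steps after $i_*$, and $\xi_-$ is its image under the inverse of the product of the steps up to $i_*$.

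With probability tending to $1$, all letters have size at most $n^{1/8}$, and all old steps lie at least a constant times $n^{1/4}$ below the new maximum. Their contribution to $\xi_\pm$ therefore tends to $e$. For the same reason, moving the ends of $nI$ by $o(n)$, as we did in Step 1, has no effect in the limit.

The logarithm of the length of a block is integrable. So is its largest step, which exceeds $t$ with probability at most $O(t^{-2})+t^4\Pr[\,|g_1|>t\,]$. By the law of large numbers, the $j$-th inserted block, counted from the maximum, contributes a factor at distance at most $e^{-\ep j+o(j)}$ from $e$, for some $\ep>0$. Thus $\xi_\pm$ converge in law to independent infinite products. Their laws are stationary for the right blocks and for the inverses of the left blocks, respectively.

\emph{Step 3. Independence.} The products of the blocks of either kind generate a dense subgroup of $G_\mu$. Indeed, let $g,h\in\supp\mu$ and let $j$ be large. If $h$ has positive height, then $h$ and $gh^j$ are concatenations of left blocks. If it has negative height, then $h$ and $h^jg$ are concatenations of right blocks.

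Ces\`aro averages of convolution powers on a compact group converge to the Haar measure of the generated subgroup. So the total rotations $k_\pm$ of the inserted left and right blocks are asymptotically independent, Haar distributed on $K_\mu$, and independent of $\xi_\pm$. Let $k_*$ be the old rotation at the maximum. The new one is $k_*k_-$, and the later part of the old path is rotated by $k'=k_*k_-k_+k_*^{-1}$. Thus the old sequence, $k'$, $k_*k_-$, $\xi_-$ and $\xi_+$ are asymptotically independent.

By Lemma \ref{lem:donsker}, the $o(n)$ inserted steps make a negligible displacement in $H$ after rescaling. So the new rescaled path and the new final rotation are, up to $o(1)$, functions of the old sequence and $k'$. They are therefore asymptotically independent of the mark, whose limit law $\nu_\rho$ is $K_\mu$-invariant. Now concatenate independent sequences for the intervals $I_j$ and the gaps between them. This only rotates each mark by the preceding final rotations, and (a) follows.

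\emph{Step 4. Proof of \emph{(b)}.} We use an argument of {\sc Furstenberg} \cite{Fu}. The subalgebra $\ef_0$ has trivial image in $\bar E_\rho$, so $xc:z\mapsto x\,czc^{-1}$ defines an action of $\wh G$ on $\bar E_\rho$. It is compatible with the action in Step 2.

Every $G_\mu$-orbit is dense. To see this, take $x\in E$ and $a\in\iota(H)$ of negative height. The maps $xa^j$ contract compact sets to the image of $x$. By cocompactness, $xa^jb_j\in G_\mu$ for a bounded sequence $b_j$, and these maps do the same.

Suppose that the image of one of the two stationary laws charges a proper algebraic set. Consider the irreducible algebraic sets of positive mass and of least dimension. Any two of them meet in a null set, so those of greatest mass form a finite non-empty family. By stationarity this family is invariant under almost every block. Its union is then a proper closed $G_\mu$-invariant set, which is impossible. Property (b) passes to $k(\xi_-^{-1}\xi_+)$ by independence.
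\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:signs}]
From any subsequence we can extract another one along which $\yb^n$ and all the countably many marks converge jointly in law. By Skorokhod's representation we may assume that they converge almost surely, to $\yb$ and $\xi_{I,\rho}$, and that $\max_{i\le n}|g_i|=o(\la)$.

Let first $f\ne0$ be a polynomial on $E$. Take $\tau_j,\sigma_j$ from Lemma \ref{lem:max}, and let $\rho_j$ be the ray of $\sigma_j$. Choose disjoint rational intervals $I_j$ around the $\tau_j$ on which $\sigma_j(w)$ is maximal only at $\tau_j$. Consider the terms of $f(u_n)$ in which every letter comes from some $nI_j$ and lies on $\rho_j$, and in which the weights used in $nI_j$ add up to $\sigma_j$. By Lemma \ref{lem:max}, compactness and \eqref{eq:term}, all other terms together are $O(e^{(\Lambda_f-\eta)\la})$ for some random $\eta>0$. The sum of the selected terms is
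\begin{equation}\label{eq:main}
f\Bigl(\prod_j(u_{I_j,\rho_j})_{\sigma_j}\Bigr)
=\exp\Bigl(\sum_j\sigma_j(W_{i_j})\Bigr)\,P\bigl((y_{(i_j)})_j\,;(\xi^n_{I_j,\rho_j})_j\bigr),
\end{equation}
where $i_j$ is the index of the maximum in $nI_j$, and $P$ is the polynomial
$$P\bigl((y_j);(\xi_j)\bigr)=f\Bigl(\prod_j\mathsf n(y_j)(\xi_j)_{\sigma_j}\Bigr).$$

We have $P\ne0$. Indeed, merging the weights that a maximiser places at the same time shows that $(\sigma_j)$ is a pattern, and the components $\xi_{\sigma_j}$ of the elements $\xi\in E_{\rho_j}$ span $\Uc_{\sigma_j}$. Moreover, $P$ depends on $\xi_j$ only through its image in $\bar E_{\rho_j}$. Otherwise $f$ would be non-zero on a product whose $j$-th factor is a product of root vectors of total weight $\sigma_j$, one of them off $\rho_j$. Placing these at $\tau_j$ would give a maximiser excluded by Lemma \ref{lem:max}.

Let $P_0$ be the part of $P$ of highest degree $d$ with respect to the dilations of the $y_j$. Then
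\begin{equation}\label{eq:lead}
\la^{-d}P\bigl((y_{(i_j)});(\xi^n_{I_j,\rho_j})\bigr)\to P_0\bigl((\yb(\tau_j));(\xi_{I_j,\rho_j})\bigr).
\end{equation}
There are countably many possible choices of $(I_j,\sigma_j)_j$. Fix one, and let $\tau_j$ be the time of the maximum of $\sigma_j(w)$ on $I_j$. Then $(\yb(\tau_j))_j$ has a density on $H^l$: condition on the increments inside the intervals, and use the densities of the increments over the gaps. By Proposition \ref{pro:marks}, the limit in \eqref{eq:lead} is almost surely non-zero. Consequently $\la^{-1}\log|f(u_n)|\to\Lambda_f$, and $f(u_n)$ eventually has the sign of that limit.

Now let $f(u,T)=\sum_if_i(u)T^i$. A difference $\Lambda_{f_i}-\Lambda_{f_j}$ is one of countably many linear forms in the values of $w$ at times of maxima over disjoint intervals. By the density just used, it is almost surely not a non-zero integer. So the numbers $\Lambda_{f_i}+i$ are distinct, and a single summand eventually determines the sign of $f(u_n,e^\la)$.

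It remains to see that the limit law does not depend on the subsequence. By \eqref{eq:zoom}, no time is a local maximum for two different rays. So for finitely many polynomials we can choose, as a function of $w$, one family of disjoint intervals with one ray each. The limit signs are then given by \eqref{eq:lead} in terms of $\yb$ and the corresponding marks. Their joint law is fixed by Proposition \ref{pro:marks}(a).
\end{proof}

\section{The limit theorem for zero rate of escape}\label{s:zero}

Apply Theorem \ref{thm:signs} to the family $\mathcal P$, and let $\Rc$ be the random set of itineraries determined by the limit signs.

\begin{thm}\label{thm:zero}
We have $\ell=0$ if and only if $v=0$. In this case
$$\frac{\dist(e,Z_n)}{\sqrt n}\to\Phi(\yb(1),\Rc)\quad\text{in law.}$$
The limit is almost surely finite. It is almost surely positive unless $G$ is compact.
\end{thm}

\begin{proof}
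We know that $\ell=0$ implies $v=0$. Let $v=0$. In a Skorokhod representation of Theorem \ref{thm:signs} every sign is eventually constant, so Proposition \ref{pro:metric} gives the convergence. By \eqref{eq:term} and Lemma \ref{lem:donsker}, the variables $(|u_n|+|c_{(n)}|)/\sqrt n$ are tight. Hence the limit is finite and $\ell=0$. Finally, the limit is at least $\|w(1)\|/A$, and $V\ne0$ if $G$ is non-compact.
\end{proof}

When $E$ is abelian, the marks disappear from the answer. We are left with paths that visit half-spaces, as in the distance estimates of \cite{Le}.

\begin{cor}\label{cor:abelian}
If $E$ is abelian, the limit is the least $q$-length of a horizontal path $\zeta$ in $H$ from $e$ to $\yb(1)H_\infty$ such that
$$\max\al(\zeta)\ge\max_{[0,1]}\al(w)\quad\text{for every root }\al\,.$$
\end{cor}

\begin{proof}
Here $\ef_0=0$, and the only pattern of a linear coordinate on $\ef_\al$ is $(\al)$. So the $\ef_\al$-component of $u_n$ has norm $e^{(M_\al+o(1))\la}$, where $M_\al=\max\al(w)$. Thus $\rb\in\Rc$ if $\max_ir^i_\al>M_\al$ for all $\al$, and only if $\max_ir^i_\al\ge M_\al$ for all $\al$. Polygonal approximation shows that $\Phi$ is at most the stated length. Conversely, by Proposition \ref{pro:metric}, $\Phi$ does not depend on the large constant $A_0$ in \eqref{eq:Phi}. As $A_0\to\infty$, nearly optimal polygons subconverge to a path of length at most $\Phi$ which satisfies the constraints.
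\end{proof}

For the groups $\R^d\rtimes\R^r$ of the Introduction, $q$ is Euclidean and $H_\infty=[H,H]$. This gives the formula stated there, and in particular \eqref{eq:sol}.

\section{The central limit theorem for positive rate of escape}\label{s:pos}

\begin{thm}\label{thm:pos}
Let $\ell>0$. Suppose that $p(g_1)$ has non-singular covariance, and that $G_\mu=G$ or $G$ is triangulable. Then $v=\Ex\,p(g_1)$ and $\ell=\|v\|$. Let $\psi(g)$ be the component of $p(g)$ in the direction of $v$. Then
$$\frac{\dist(e,Z_n)-\psi(Z_n)}{\sqrt n}\to0\quad\text{in probability.}$$
Hence $(\dist(e,Z_n)-\ell n)/\sqrt n$ converges in law to a centred normal variable with variance $\operatorname{Var}\psi(g_1)>0$.
\end{thm}

Under these hypotheses $K_\mu=K$, and $v\ne0$ by Theorem \ref{thm:zero}. We use the group $F$ with its extra generator $\chi$. Since $\psi$ is a $1$-Lipschitz homomorphism, the \emph{excess}
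$$\kappa(g)=|g|-\psi(g)$$
is non-negative and subadditive. Call a family $c_\la\in\Cc$, defined for all large real $\la$, \emph{cheap} if $\kappa(c_\la)=o(\la)$. Let
$$R=\bigl\{\lim\delta_{1/\la}\,y(c_\la):\ (c_\la)\text{ cheap}\bigr\}\subset F\,.$$
Multiplying on the right by elements that grow slowly enough, we can arrange that $k(c_\la)\to e$ without changing the limit. We always do so. It follows that $R$ is a semigroup. It is invariant under dilations, and closed by a diagonal argument.

The definition of $R$ only asks that a point be reached approximately. In the interior this suffices for reaching it exactly.

\begin{lem}\label{lem:interior}
If $\delta_{1/\la}y(c_\la)$ tends to an interior point $x_0$ of $R$ along a sequence $\la\to\infty$, then $\kappa(c_\la)=o(\la)$ along that sequence.
\end{lem}

\begin{proof}
Choose a compact neighbourhood $O$ of $x_0$ and $0<\eta<1$ with $O\,(\delta_\eta x_0)^{-1}\subset R$. The function $m(\la)=\sup\{\kappa(c):\delta_{1/\la}y(c)\in O\}$ is locally bounded. Suppose that $\delta_{1/\la}y(c)\to x\in O$ along some sequence, and take a cheap family $c'$ with limit $x(\delta_\eta x_0)^{-1}$. Then $\delta_{1/(\eta\la)}y(c'^{-1}c)\to x_0$, so $\kappa(c)\le\kappa(c')+m(\eta\la)$ eventually. By compactness, $m(\la)\le m(\eta\la)+o(\la)$. Iteration gives $m(\la)=o(\la)$.
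\end{proof}

Let $X\in\gf$ be the shortest vector with $p(X)=v$. Then $\|X+\xi\|-\psi(X+\xi)=O(\|\xi\|^2)$. Therefore
\begin{equation}\label{eq:quad}
\text{a path of duration $t$ and velocity $X+O(\ep)$ has excess $O(\ep^2t)$.}
\end{equation}
Let $\Theta$ be the $\mathfrak k$-component of $X$, and write $\pi(X)=v+v'$ with $v'\perp V^K$. Transporting the metric by an inner automorphism changes $|g|$ by a bounded amount. By \eqref{eq:cocycle} we may thus assume that $\Theta v'=0$.

\begin{lem}\label{lem:H}
$H\subset R$.
\end{lem}

\begin{proof}
The function $q_0=q-\psi$ on $V$ is non-negative, sublinear and $K$-invariant. We claim that $q_0(v+\ep Y)=O(\ep^2)$ for every $Y\in V$. By convexity it suffices to treat two cases.

If $Y\in V^K$, use a constant velocity $X+\ep\xi$ with $p(\xi)=Y$. By \eqref{eq:quad}, a limit point of the mean displacement in $V$ has $q_0=O(\ep^2)$. Its $K$-average is $v+\ep Y$, and averaging does not increase $q_0$.

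If $Y\perp V^K$, lift it to $\tilde Y\in[\mathfrak k,\sfr]\subset\gf\cap\sfr$ and use the velocity $X+\ep\,e^{-t\Theta}\tilde Y$. The rotation at time $t$ is $e^{t\Theta}$, so $q_0(v+v'+\ep Y)=O(\ep^2)$. Applying this to $k^{-1}Y$ gives $q_0(v+kv'+\ep Y)=O(\ep^2)$, and we average over $k\in K$. This proves the claim.

Now take $y(c_\la)=\exp\la(Y+L\chi)$, so that $\delta_{1/\la}y(c_\la)\to\exp Y$. Since $\iota(\chi)=\iota(v)$, Lemma \ref{lem:q} gives $\kappa(c_\la)/\la\to q_0(Lv+Y)=O(1/L)$. Letting $L$ grow slowly shows that $\exp Y\in R$. These elements generate $H$.
\end{proof}

The roots that vanish on $v$ produce coordinates of size comparable to $\sqrt n$, as in the centred case. The next lemma shows that they now cause no excess.

\begin{lem}\label{lem:absorb}
For each $M>0$ there is a family $a_\la\in\Cc$ with $\delta_{1/\la}y(a_\la)\to e$ and $k(a_\la)\to e$, such that $\kappa(ua_\la)$ and $\kappa(a_\la u)$ are $o(\la)$, uniformly over $u\in E_v$ with $\sz u\le M\la$.
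\end{lem}

\begin{proof}
Write $u=x_1\cdots x_N$ with letters $x_j\in\exp\ef_{\al_j}$ of size at most $AM\la$, for a fixed sequence of roots with $\al_j(v)=0$. Choose $Y_j\in V$ with $\al_j(Y_j)>AM$. Take cheap families $b_j$, $b_j'$ with limits $\exp(\pm Y_j)$, and put $a_\la=b_1b_1'\cdots b_Nb_N'$. Let $h_j$ be the initial part of this product that ends with $b_j$. Then $\al_j(\pi(h_j))=\la\al_j(Y_j)+o(\la)$, so $h_j^{-1}x_jh_j$ is bounded. Inserting this element after $b_j$, for each $j$, turns $a_\la$ into $ua_\la$. This proves the first assertion. Conjugation by $a_\la$ changes sizes in $E_v$ by $o(\la)$, so the second one follows if we start from $M+1$.
\end{proof}

\begin{lem}\label{lem:chi}
$\exp\chi\in R$.
\end{lem}

\begin{proof}
The geodesic $\exp tX$ has the lateral drift $v'$, which we shall cancel by turning slowly. For a piecewise smooth path $\theta$ in the Lie group $k(G)$, let $h$ be the path in $H$ with $h(0)=e$ and $h^{-1}\dot h=\theta(t)v'$. It lies in the subgroup $H'$ generated by the span of $Kv'$. Let $\theta$ range over loops at $e$ of arbitrary duration. The endpoints of $h$ form a semigroup whose closure contains $\exp(tkv')$ for all $t\ge0$ and $k\in K$. The $K$-average of $v'$ is $0$, so the convex cone generated by $Kv'$ is a vector space. By Trotter's formula the semigroup is dense in $H'$.

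By compactness, finitely many loops suffice to lead from any point of the closed unit ball of $H'$ back into that ball. Concatenating them, we obtain a path $\theta$ on $[0,\infty)$ with bounded velocity for which $h$ is bounded.

The path $\theta(t/\la)e^{t\Theta}$ has velocity $\Theta+O(1/\la)$. So it is the rotation of a path $g(t)$ in $G$ with velocity $X+O(1/\la)$. Let $m=\lfloor\la^2\rfloor$. By \eqref{eq:quad}, $\kappa(g(m))=O(1)$. The velocity of $\pi(g(t))$ is $v+\theta(t/\la)v'+O(1/\la)$. Hence $s(g(t))$ agrees modulo $E$ with $\iota(y(t))$, where
$$y^{-1}\dot y=\theta(t/\la)v'+\chi+\omega(t)\,.$$
Here $\omega$ is a bounded function with values in the Lie algebra of $H$, and its $V$-part is $O(1/\la)$. In particular $\delta_{1/\la}(\chi+\omega)=O(\la^{-2})$. If we write $\delta_{1/\la}y(t)=z(t)h(t/\la)$, then
$$z^{-1}\dot z=\Ad(h(t/\la))\,\delta_{1/\la}(\chi+\omega)=O(\la^{-2})\,.$$
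So $\delta_{1/\la}y(m)$ is bounded, and its $\chi$-coordinate tends to $1$.

Put $c=(y(m),k(g(m)))$. Apply Lemma \ref{lem:straight} to the unit time steps of $g$, with $b=v$. For large $\la$ we can take $M_-=0$ and $M_0=O(\la)$. Thus $\kappa(u'c)=O(\log\la)$ for some $u'\in E_v$ of size $O(\la)$. By Lemma \ref{lem:absorb}, the family $a_\la c=(a_\la u'^{-1})(u'c)$ is cheap.

The group $F$ is the semidirect product of $H$ and the normal subgroup generated by $\exp\R\chi$. Using Lemma \ref{lem:H} and compactness, we can remove the $H$-component by a further cheap factor. We obtain a cheap family $c_\la$ with
$$\delta_{1/\la}y(c_\la)=\exp\bigl(\chi+\zeta_\la+o(1)\bigr),$$
where $\zeta_\la$ is bounded and has only components of degree $\ge3$. For fixed $j$, the family $(c_{\la/\sqrt j})^j$ is cheap, and its rescaled $F$-component is within $O(j^{-1/2})+o(1)$ of $\exp\chi$. It remains to let $j$ grow slowly.
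\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos}]
By Lemmas \ref{lem:H} and \ref{lem:chi} and Trotter's formula, $R$ contains $\exp t(\chi+Y_0+Y)$ for all $t\ge0$ and $Y\in V$. By the support theorem \cite{SV1}, the support of $\yb(1)$ lies in the closure of the set of products of such elements, hence in $R$. Almost surely, the continuous density of $\yb(1)$ is positive at $\yb(1)$. So $R$ contains a neighbourhood of $\yb(1)$ in the hypersurface where the $\chi$-coordinate is $1$. By dilation invariance, $\yb(1)$ is an interior point of $R$.

Apply Lemma \ref{lem:straight} to the walk, with $b=v$. For $\gamma\in\Omega$, the sequence $\gamma(W_i)$ is a real random walk with drift $\gamma(v)$. So for the optimal bounds, $M_0/\sqrt n$ is tight and $(M_-+r)/\sqrt n\to0$ in probability. Passing to subsequences and to a Skorokhod representation, we may assume that almost surely $\yb^n(1)\to\yb(1)$ and
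$$Z_n=x\,u'\,c_{(n)}\,x'\,,\qquad |x|+|x'|=o(\la)\,,\quad u'\in E_v\,,\quad\sz{u'}=O(\la)\,,$$
where $\la=\sqrt n$. Lemmas \ref{lem:absorb} and \ref{lem:interior} now give
$$0\le\kappa(Z_n)\le|x|+\kappa(u'a_\la)+\kappa(a_\la^{-1}c_{(n)})+|x'|=o(\la)\,.$$
The other assertions follow from the classical limit theorems for $\psi(Z_n)$.
\end{proof}

We finally return to continuous time.

\begin{cor}\label{cor:BM}
Let $M$ be a connected Riemannian manifold with a closed, connected, transitive group of isometries $G$. Let $(B_t)$ be the diffusion with generator $\frac12\Delta+Y$, where $Y$ is a $G$-invariant vector field, and let $\ell$ be its rate of escape.

\emph{(i)} If $\ell=0$, then $\dist(B_0,B_t)/\sqrt t$ converges in law as $t\to\infty$, to the limit of Theorem \ref{thm:zero}.

\emph{(ii)} If $\ell>0$ and $G$ is amenable, then $(\dist(B_0,B_t)-\ell t)/\sqrt t$ converges in law to a standard normal variable.
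\end{cor}

\begin{proof}
Give $G$ a left invariant metric for which $G\to M$ is a Riemannian submersion with compact, totally geodesic fibres. Distances in $G$ and $M$ differ by a bounded amount, and $B_t$ is the image of a Brownian motion on $G$ with left invariant drift. Its law at time $1$ has a positive density, and its maximal displacement in unit time has all moments. So it suffices to consider integer times. If $\ell=0$, then $G$ is amenable by \cite{Gu}, and Theorem \ref{thm:zero} applies. In case (ii) we use Theorem \ref{thm:pos}. The image of the diffusion under $\psi$ is a standard real Brownian motion with drift, so the variance is $1$.
\end{proof}

Our results leave three questions open. They do not cover manifolds without a transitive amenable group of isometries. For walks on lattices, they concern the distance of the ambient Lie group and not word metrics. And when $E$ is non-abelian, we do not know whether the limit in Theorem \ref{thm:zero} can really depend on the marks, or is always a function of the diffusion $\yb$ alone.

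\end{document}
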